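\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ddc}{\mathrm{dd}^c}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Arithmetic Erd\H{o}s--Tur\'an inequalities]{Arithmetic Erd\H{o}s--Tur\'an inequalities and\\ stability of height minimizers}
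\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Erd\H{o}s--Tur\'an inequality has an arithmetic form: the conjugates of an algebraic number of small height and large degree are close to the uniform distribution on the unit circle. We prove a sharp inequality of this kind in every dimension. On a smooth projective variety over a number field, with a H\"older continuous semipositive adelic metric, the Wasserstein-1 distance from a Galois orbit to the equilibrium measure is $O((h+\omega^{-1}\log(2+\omega))^{1/2})$. Here $h$ is the excess of the height of the orbit over that of the variety, and $\omega$ is the least degree of a hypersurface section through the orbit. This gives the optimal exponent in the equidistribution theorems of Szpiro--Ullmo--Zhang and Yuan, and extends the inequality of Favre and Rivera-Letelier from the projective line to all dimensions. On algebraic tori and abelian varieties we also bound the Wasserstein-infinity distance, with the exponents that Shu and Wang found for Riesz energies. As an application, periodic points of endomorphisms of $\bP^d$ over $\overline{\Q}$ equidistribute with the optimal exponential rate.
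\end{abstract}
\maketitle

\noindent\textbf{Keywords.} Erd\H{o}s--Tur\'an inequality, small points, Wasserstein distance, energy minimization, potential theory, stability

\section{Introduction}

\subsection{Main Theorem}
Erd\H{o}s and Tur\'an \cite{ET} bounded the angular discrepancy of the roots of a polynomial by the square root of its normalized logarithmic size on the unit circle. Shu and Wang found the optimal constant \cite{SW1}, and then carried the potential theory behind the inequality to $\bT^n=(\R/\Z)^n$. One of their results \cite[\S1.2]{SW2} is a stability estimate for the minimizer of the Riesz energy. For $n\ge2$, $s<n$ and every probability measure $\rho$ on $\bT^n$,
\begin{equation}\label{SW}
d_\infty(\rho,1)\lesssim \cE_s[\rho]^{\frac1{2n-s}},\qquad \cE_s[\rho]:=\frac12\sum_{0\ne k\in\Z^n}|k|^{s-n}|\hat\rho(k)|^2 ,
\end{equation}
where $d_p$ denotes the Wasserstein-$p$ distance and $1$ is the uniform distribution.

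In dimension one, stability estimates have an arithmetic meaning. The discriminant of an irreducible integer polynomial is a nonzero integer, so the logarithmic energy of its roots is controlled by their Weil height $h$. Favre and Rivera-Letelier \cite{FRL} used this to prove that a finite Galois-invariant set $F\subset\bP^1(\overline\Q)$, with mean height $h(F)$ and empirical measure $\rho_F$, satisfies
\begin{equation}\label{FRL}
d_1(\rho_F,\mu)\lesssim\Big(h(F)+\frac{\log(2+\#F)}{\#F}\Big)^{1/2},
\end{equation}
where $\mu$ is the uniform distribution on the unit circle. They proved the same for the canonical height and the equilibrium measure of any rational map over $\overline\Q$.

In higher dimensions, Riesz energies are no longer logarithms of algebraic numbers, and this argument is lost. Points of small height still equidistribute, by theorems of Szpiro, Ullmo and Zhang \cite{SUZ}, Bilu \cite{Bi} and Yuan \cite{Yu}, but these theorems give no rate. We extend \eqref{FRL} to their setting. Three things change:
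\begin{itemize}
\item \textbf{Dimension}: $\bP^1$ becomes any smooth projective variety over a number field.
\item \textbf{Potential}: the logarithmic potential becomes any H\"older continuous semipositive adelic metric.
\item \textbf{Degree}: $\#F$ becomes the least degree of a hypersurface section through $F$, suitably averaged.
\end{itemize}

Let $K$ be a number field, and let $X\subset\bP^M_K$ be a smooth, geometrically connected projective variety of dimension $d\ge1$. Put $L=\cO_X(1)$; every ample line bundle has a power of this form. Let $\hX\subset\mathbb A^{M+1}\setminus\{0\}$ be the cone over $X$. For a place $v$ of $K$, put $|z|_v=\max_i|z_i|_v$ and $\nu_v=[K_v:\Q_v]/[K:\Q]$.

An \emph{adelic metric} on $L$ is a family $G=(G_v)$ of continuous Galois-invariant functions on $\hX(\C_v)$ such that $G_v-\log|\cdot|_v$ descends to a bounded function on $X(\C_v)$, which is zero for all but finitely many $v$. If $z\in\hX(K')$ lies above $x\in X(\Kb)$, the height of $x$ is
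\begin{equation}\label{height}
h_G(x)=\sum_v\frac{\nu_v}{[K':K]}\sum_{\sigma:K'\to\C_v}G_v(\sigma z),
\end{equation}
where $\sigma$ runs over $K$-embeddings. We make two assumptions:
\begin{itemize}
\item (\textbf{H1}) $G$ is semipositive in the sense of Zhang \cite{Zh}.
\item (\textbf{H2}) There are $A>0$ and $0<\alpha\le1$ such that $|G_v(z')-G_v(z)|\le A|z'-z|_v^\alpha$ for all $v$ and all $z,z'\in\hX(\C_v)$ with $|z|_v=1$ and $|z'-z|_v\le1/2$.
\end{itemize}
Under (\textbf{H1}), the metrized bundle $\overline L$ defines the normalized height $h_G(X)=\overline L^{d+1}/((d+1)[K:\Q]\deg X)$, and an equilibrium probability measure $\mu_v$ at each place. At an archimedean place $\mu_v=(\ddc G_v)^d/\deg X$. At a finite place $\mu_v$ is the measure of Chambert-Loir \cite{CL} on the Berkovich space.

Both assumptions hold for the canonical metric of any endomorphism $f$ of $X$ with $f^*L\cong L^q$, $q\ge2$, and then $h_G(X)=0$; see Lemma \ref{lem_dyn}. This covers the Weil height on $\bP^d$ and the N\'eron--Tate height on an abelian variety.

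Let $F\subset X(\Kb)$ be a nonempty finite set, invariant under $\mathrm{Gal}(\Kb/K)$. Write $h_G(F)$ for its mean height and $\rho_{F,v}$ for its empirical measure at the place $v$. Define
\begin{equation}\label{Hdef}
\Omega[F]:=\inf_P\frac{\#F\cdot\deg P}{\sum_{x\in F}\ord_xP},\qquad
\cH[F]:=\big(h_G(F)-h_G(X)\big)_++\frac{\log(2+\Omega[F])}{\Omega[F]} .
\end{equation}
The infimum is over nonconstant forms $P$ over $\Kb$ that do not vanish identically on $X$, and $\ord_x$ is the order of vanishing on $X$. For $X=\bP^1$ we have $\Omega[F]=\#F$. If $F$ is a single Galois orbit, Lemma \ref{lem_omega} gives
\[
\Omega[F]\asymp\omega[F]:=\text{the least degree of a hypersurface that contains $F$ but not $X$}.
\]

At a finite place $v$ the test functions are the \emph{model functions} $\phi=\log\max_i|P_i|_v-\log\max_j|Q_j|_v$. Here the $P_i$ and $Q_j$ are forms over $K$ of one degree, and neither family has a common zero on $X$.

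\begin{theorem}\label{thm1}
Let $G$ satisfy \textnormal{(\textbf{H1})} and \textnormal{(\textbf{H2})}, and let $F\subset X(\Kb)$ be nonempty, finite and Galois-invariant.
\begin{enumerate}
\item[\textnormal{(i)}] If $v$ is archimedean, then
\begin{equation}\label{main}
d_1(\rho_{F,v},\mu_v)\lesssim\cH[F]^{1/2}.
\end{equation}
\item[\textnormal{(ii)}] If $v$ is finite and $\phi$ is a model function, then $\big|\int\phi\,\rd(\rho_{F,v}-\mu_v)\big|\lesssim\cH[F]^{1/2}$.
\item[\textnormal{(iii)}] On every abelian variety with a N\'eron--Tate height, \eqref{main} is sharp up to the constant.
\end{enumerate}
The implied constants depend on $K$, $X$, $G$, and in \textnormal{(ii)} on $v$ and $\phi$. They do not depend on $F$.
\end{theorem}

\begin{remark}
Theorem \ref{thm1} contains the qualitative theorems for these metrics, because $\omega[F_j]\to\infty$ along any generic sequence of orbits of bounded height. Indeed, the forms of degree $k$ vanishing on $F_j$ make up a $K$-rational subspace, cut out by boundedly many linear conditions of bounded height. By Northcott's theorem there are finitely many such subspaces. So if $\omega[F_j]\le k$ infinitely often, then infinitely many $F_j$ lie on one hypersurface section.
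\end{remark}

In two classical cases the equilibrium measure at an archimedean place $v$ is the uniform distribution on a real torus $\bT^n$:
\begin{itemize}
\item (\textbf{T}) $X=\bP^d$ with the Weil height, $d\ge2$, and $F\subset(\Kb{}^*)^d$. Put $n=d$ and $\tau=1$. Let $\rho_F$ be the distribution on $\bT^n$ of the arguments, divided by $2\pi$, of the points of $F$.
\item (\textbf{A}) $X$ is an abelian variety with a N\'eron--Tate height. Put $n=2d$ and $\tau=2$. Let $\rho_F$ be the image of $\rho_{F,v}$ under a fixed isomorphism of real Lie groups $X(\C)\cong\bT^n$.
\end{itemize}
In these cases we can also bound $d_\infty$, the distance used in \cite{SW2} as the higher-dimensional discrepancy.

\begin{theorem}\label{thm2}
In cases \textnormal{(\textbf{T})} and \textnormal{(\textbf{A})} the following hold.
\begin{enumerate}
\item[\textnormal{(i)}] $\sum_{0<|k|\le R}|\hat\rho_F(k)|^2\lesssim R^\tau\,\cH[F]$ for $1\le R\le\cH[F]^{-1/(n+\tau)}$.
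\item[\textnormal{(ii)}] $d_\infty(\rho_F,1)\lesssim\cH[F]^{1/(n+\tau)}$.
\item[\textnormal{(iii)}] In case \textnormal{(\textbf{T})} over $\Q$, \textnormal{(ii)} is sharp up to the constant for every $d\ge2$.
\end{enumerate}
\end{theorem}

The exponent in (ii) is that of \eqref{SW} with $s=n-\tau$. Thus the Weil height has the stability exponent of the Riesz energy with $s=n-1$, and the N\'eron--Tate height has that of the Coulomb energy.

We turn to earlier work. Mignotte \cite{Mi} combined the Erd\H{o}s--Tur\'an inequality with Siegel's lemma to bound the discrepancy of conjugates by their height. The energy method in dimension one is due to Favre and Rivera-Letelier \cite{FRL} and Petsche \cite{Pe}, and to Baker and Petsche \cite{BP} for elliptic curves.

For algebraic tori of higher dimension, quantitative results were obtained by D'Andrea, Narv\'aez-Clauss and Sombra \cite{DNS}, Baker and Masser \cite{BM}, and Carneiro and Das \cite{CD}. They project to dimension one by characters. This gives the exponent $1/2$ for test functions with sufficiently summable Fourier series, but not for all Lipschitz functions. Theorem \ref{thm2}(i) bounds a whole sum of squared Fourier coefficients by the quantity that such a projection gives for one term. On the other hand, the results of \cite{DNS,CD} involve a generalized degree that can exceed $\omega[F]$, so for very regular test functions on tori they are not superseded.

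The closest result we know is due to Yap \cite{Ya}. For polarized endomorphisms, archimedean places and smooth test functions, he proved that small points outside a hypersurface of controlled degree are equidistributed to a prescribed precision. To our knowledge, \eqref{main} is the first bound in dimension $d\ge2$ with the optimal exponent in both the height and the degree. We do not know whether the logarithm in \eqref{Hdef} can be removed from \eqref{main}, and we have not computed the constants.

\subsection{Application on Periodic Points}
Let $f$ be an endomorphism of $\bP^d$ of algebraic degree $q\ge2$, with equilibrium measure $\mu_f$. Let $F_\ell$ be the finite set of solutions of $f^\ell(x)=x$. Briend and Duval \cite{BD} proved that $q^{-d\ell}$ times the counting measure of the repelling points in $F_\ell$ converges to $\mu_f$. An exponential rate was obtained by Yap \cite{Ya} for surfaces over number fields, and by De Th\'elin, Dinh and Kaufmann \cite{DDK} for all endomorphisms of $\bP^d(\C)$. For maps with algebraic coefficients, Theorem \ref{thm1} gives the optimal exponent, as \cite{FRL} did for $d=1$.

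\begin{theorem}\label{thm3}
If $f$ is defined over $\overline\Q$, then the uniform probability measure $\rho_\ell$ on $F_\ell$ satisfies
\[
d_1(\rho_\ell,\mu_f)\lesssim_f\sqrt{\ell}\;q^{-\ell/2}.
\]
For Latt\`es maps, $d_1(\rho_\ell,\mu_f)\gtrsim_f q^{-\ell/2}$.
\end{theorem}

\begin{proof}
Take the canonical metric of $f$ over a field of definition. Then $h_G(F_\ell)=h_G(X)=0$, so it suffices to show that $\Omega[F_\ell]\gtrsim q^\ell$.

Write $f^\ell=(g_0:\dots:g_d)$. The forms $z_ig_j-z_jg_i$ have degree $q^\ell+1$, and their common zero set is the finite set $F_\ell$. Hence, given a nonzero form $P$, any $d-1$ general linear combinations of them meet $\{P=0\}$ in a finite set. At each $x\in F_\ell$ the intersection multiplicity is at least $\ord_xP$. By B\'ezout's theorem,
\[
\sum_{x\in F_\ell}\ord_xP\le(q^\ell+1)^{d-1}\deg P .
\]
Since $\#F_\ell\gtrsim q^{d\ell}$ by \cite{BD}, we get $\Omega[F_\ell]\gtrsim q^\ell$.

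For a Latt\`es map, $\mu_f$ is absolutely continuous \cite{BeDu}. As $\#F_\ell\lesssim q^{d\ell}$, the $cq^{-\ell/2}$-neighborhood of $F_\ell$ has volume $O(c^{2d})$. For a small fixed $c$ it therefore carries at most half of the mass of $\mu_f$, which gives the lower bound.
\end{proof}

\subsection{Method}
We follow the variational principle of \cite{SUZ}: perturb the metric by a test function, find a form that is small for the perturbed metric, and evaluate it on $F$.

\subsubsection{Order of vanishing}
The small form is useless if it vanishes on $F$. One remedy is to bound its degree, which calls for an effective arithmetic Hilbert--Samuel theorem. We instead allow any degree $k$, and apply the product formula to the first nonvanishing Taylor coefficient at each point. If its order is $m$, Cauchy's estimate on discs of radius $r$ costs $\frac mk\log\frac1r+r^\alpha$. By definition, the mean of $m/k$ over $F$ is at most $1/\Omega[F]$, whatever $k$ is. So the usual asymptotic theorem suffices.

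Estimating jets at all places is a standard device of transcendence theory; see \cite{Bo}. The comparison of $\Omega$ with $\omega$ is the theorem of Waldschmidt and Skoda \cite{Wa}, in the form given by the method of Esnault and Viehweg \cite{EV}.

\subsubsection{Energy}
We need to know how the height of $X$ responds to a perturbation $\phi$. Using the envelopes and energy functionals of \cite{BB,BBGZ}, we show that the response is at least its linearization, minus a Dirichlet-type integral of $\phi$. For Lipschitz $\phi$ this plays the role of the Coulomb transport inequality \cite{CHM}, and it gives Theorem \ref{thm1}.

\subsubsection{Fourier analysis}
For Theorem \ref{thm2} we take test functions that oscillate at scale $r$, and estimate the Dirichlet-type integral ball by ball. This bounds a Riesz energy of a mollification of $\rho_F$, and then \eqref{SW} applies.

\subsection{Notations}
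The absolute value $|\cdot|_v$ extends the usual one on $\Q_v$, and $\C_v$ is the completion of an algebraic closure of $K_v$. For each $v$ we fix a $K$-embedding $\Kb\to\C_v$. We write $h_0\ge0$ for the Weil height, which corresponds to $G_v=\log|\cdot|_v$. Once $v$ is fixed, $G+\phi$ is the metric obtained by adding $\phi$ to $G_v$ alone. By \eqref{height},
\begin{equation}\label{twist}
h_{G+\phi}(F)=h_G(F)+\nu_v\int\phi\,\rd\rho_{F,v}.
\end{equation}
For a form $P$ over $K$ of degree $k\ge1$, not identically zero on $X$, put
\[
\|P\|_{G,v}=\sup_{\hX(\C_v)}|P|_v\,e^{-kG_v},\qquad \Lambda_G(P)=-\frac1k\sum_v\nu_v\log\|P\|_{G,v},\qquad \Lambda_G=\sup_P\Lambda_G(P).
\]
Distances on $X(\C)$ refer to a fixed Riemannian metric, and $\ddc=\frac i\pi\partial\bar\partial$. Constants $C,c>0$ never depend on $F$.

\section{A lower bound for the height}\label{sec_height}
Fix a finite set $S$ of places containing the archimedean ones, and fix $A>0$ and $0<\alpha\le1$. We say that $G$ has \emph{type} $(S,A,\alpha)$ if it satisfies (\textbf{H2}) with these constants, $|G_v-\log|\cdot|_v|\le A$ for all $v$, and $G_v=\log|\cdot|_v$ for $v\notin S$. In this section $G$ is any metric of this type, not necessarily semipositive. Constants depend only on $K$, $X$ and the type.

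\begin{proposition}\label{prop_height}
If $\lambda\le\min\{\Lambda_G,A\}$, then every nonempty finite set $F\subset X(\Kb)$ satisfies
\[
h_G(F)\ge\lambda-C\,\frac{\log(2+\Omega[F])}{\Omega[F]}.
\]
\end{proposition}

We need two facts about the tangent spaces $T_z\hX$, which we view as linear subspaces of $\mathbb A^{M+1}$. They are proved in Appendix \ref{app_disc}.

\begin{lemma}\label{lem_disc}
\begin{enumerate}
\item[\textnormal{(i)}] There are $\kappa_v\in(0,1]\cap|\C_v|_v$, equal to $1$ for all but finitely many $v$, with the following property. Let $z\in\hX(\C_v)$ and $w\in T_z\hX$ satisfy $|z|_v=1$ and $|w|_v\le\kappa_v$. Then there is a power series $\gamma$, convergent on $|t|_v<1$ with values in $\hX(\C_v)$, such that $\gamma(0)=z$, $\gamma'(0)=w$ and $|\gamma(t)-z|_v\le|t|_v$.
\item[\textnormal{(ii)}] For every $z\in\hX(\Kb)$, the space $T_z\hX$ has a basis whose coordinates are the values at $z$ of forms of a common degree $e$ over $\cO_K$. These forms belong to a finite list depending only on $X$.
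\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem_jet}
Let $P$ be a form over $K$ of degree $k\ge1$, not identically zero on $X$. Let $x\in X(\Kb)$ and $m=\ord_xP$. Then for $0<r\le1/2$,
\begin{equation}\label{jet}
h_G(x)\ge\Lambda_G(P)-C\,\frac mk\Big(h_0(x)+\log\frac1r\Big)-Cr^\alpha .
\end{equation}
\end{lemma}

\begin{proof}
Enlarge $S$ so that $\kappa_v=1$ for $v\notin S$. At a point $z\in\hX$ where $P|_{\hX}$ has order $m$, its leading term is a nonzero homogeneous polynomial $P_z$ of degree $m$ on $T_z\hX$. For every analytic curve $\gamma$ in $\hX$ with $\gamma(0)=z$,
\begin{equation}\label{lead}
P(\gamma(t))=P_z(\gamma'(0))\,t^m+O(t^{m+1}).
\end{equation}

\textbf{Step 1: the estimate at one place.} We claim that for such $z\in\hX(\C_v)$ and every nonzero $w\in T_z\hX$,
\begin{equation}\label{local}
\log|P_z(w)|_v\le\log\|P\|_{G,v}+kG_v(z)+m\log\frac{|w|_v}{\kappa_v|z|_v}+\mathbf 1_{v\in S}\Big(m\log\frac1r+kAr^\alpha\Big).
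\end{equation}
Both sides increase by $k\log|a|_v$ when $(z,w)$ is replaced by $(az,aw)$, and by $m\log|a|_v$ when $w$ alone is replaced by $aw$. So we may assume $|z|_v=1$ and $|w|_v=\kappa_v$. Let $\gamma$ be given by Lemma \ref{lem_disc}(i).

If $v\in S$, then (\textbf{H2}) gives
\[
|P(\gamma(t))|_v\le\|P\|_{G,v}\exp\big(kG_v(z)+kAr^\alpha\big)\qquad\text{for }|t|_v\le r.
\]
Cauchy's estimate holds over $\C_v$ at every place. Applied to \eqref{lead}, it gives \eqref{local}. If $v\notin S$, then $|\gamma(t)|_v=1$ and $|P(\gamma(t))|_v\le\|P\|_{G,v}$ for all $|t|_v<1$. Letting the radius tend to $1$ in Cauchy's estimate gives \eqref{local} again.

\textbf{Step 2: choice of a direction.} Choose $z\in\hX(\Kb)$ above $x$, and let $w_0,\dots,w_d$ be the basis from Lemma \ref{lem_disc}(ii). Tuples of roots of unity are Zariski dense, so there are roots of unity $\zeta_j$ such that $w=\sum_j\zeta_jw_j$ satisfies $P_z(w)\ne0$. Let $K'$ be a finite extension of $K$ containing the $\zeta_j$ and the coordinates of $z$. For every $K$-embedding $\sigma:K'\to\C_v$,
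\begin{equation}\label{wsize}
|\sigma w|_v\le B_v|\sigma z|_v^{e},
\end{equation}
where $B_v=1$ for finite $v$ and $B_v\le C$ for archimedean $v$. In particular, this bound is independent of $m$ and $k$.

\textbf{Step 3: the product formula.} Since $P$ is defined over $K$, we have $\sigma(P_z(w))=P_{\sigma z}(\sigma w)$. Apply \eqref{local} to $(\sigma z,\sigma w)$, and sum over $v$ and $\sigma$ with weights $\nu_v/[K':K]$. The left side sums to zero because $P_z(w)\in K'^*$. Using \eqref{height} and \eqref{wsize}, we obtain
\[
0\le-k\Lambda_G(P)+kh_G(x)+m\big((e-1)h_0(x)+C\big)+Cm\log\frac1r+Ckr^\alpha .
\]
Divide by $k$ and use $\log(1/r)\ge\log2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_height}]
Given $\delta>0$, choose $P$ with $\Lambda_G(P)\ge\lambda-\delta$. We claim that every $x\in X(\Kb)$ satisfies
\begin{equation}\label{pointwise}
h_G(x)\ge\lambda-\delta-C\,\frac{\ord_xP}{\deg P}\log\frac1r-Cr^\alpha\qquad(0<r\le1/2).
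\end{equation}
This is clear if $h_G(x)\ge\lambda$. Otherwise $h_0(x)\le h_G(x)+C\le A+C$, and it follows from \eqref{jet}. By \eqref{Hdef}, the mean of $\ord_xP/\deg P$ over $F$ is at most $1/\Omega[F]$. Average \eqref{pointwise} over $F$, take $r=(2+\Omega[F])^{-1/\alpha}$, and let $\delta\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm1}, parts (i) and (ii)}\label{sec_main}
We use the following known results.
\begin{itemize}
\item (\textbf{F1}) If $G$ is semipositive, then $\Lambda_G\ge h_G(X)$. This is the arithmetic Hilbert--Samuel theorem combined with Minkowski's theorem \cite[\S1]{Zh}. These produce sections of $L^k$, and a high power of such a section is the restriction of a form.
\item (\textbf{F2}) Let $v$ be complex and $G$ semipositive, and let $\Theta=\ddc G_v$ be the curvature current on $X(\C)$. If $u$ is continuous on $X(\C)$ and $\Theta_u:=\Theta+\ddc u\ge0$, then $G+u$ is semipositive, and
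\[
h_{G+u}(X)-h_G(X)=\frac{\nu_v}{(d+1)\deg X}\sum_{j=0}^d\int u\,\Theta^j\wedge\Theta_u^{d-j}.
\]
See \cite{Zh,BB}.
\item (\textbf{F3}) In the setting of (\textbf{F2}), let $\phi$ be continuous on $X(\C)$. The \emph{envelope} of $\phi$ is the largest $\Theta$-plurisubharmonic function $u\le\phi$. It is continuous, and the measure $\Theta_u^d$ is carried by $\{u=\phi\}$ \cite{BB,GZ}. Note that $\min\phi\le u\le\phi$.
\item (\textbf{F4}) Let $v$ be finite, $G$ semipositive and $\phi$ a model function. Then for rational $t$ with $|t|\le1$,
\[
\Lambda_{G+t\phi}\ge h_G(X)+\nu_vt\int\phi\,\rd\mu_v-C_\phi t^2.
\]
This is the consequence of Yuan's arithmetic bigness theorem established in \cite[\S3]{Yu}.
\end{itemize}

When $v$ is real, we replace $K$ by $K(\sqrt{-1})$. This does not change $\cH[F]$, $\rho_{F,v}$ or $\mu_v$, and $F$ remains Galois-invariant. So we may assume that an archimedean place $v$ is complex.

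For $\phi\in C^\infty(X(\C))$ with envelope $u$, define
\begin{equation}\label{Qdef}
T_\phi=\sum_{j=0}^{d-1}\Theta^j\wedge\Theta_u^{d-1-j},\qquad Q[\phi]=\int \rd\phi\wedge\rd^c\phi\wedge T_\phi .
\end{equation}
The current $T_\phi$ is closed and positive, and its cohomology class is $d\cdot c_1(L)^{d-1}$.

\begin{lemma}\label{lem_energy}
If $u$ is the envelope of $\phi\in C^\infty(X(\C))$, then
\[
h_{G+u}(X)\ge h_G(X)+\nu_v\int\phi\,\rd\mu_v-\frac{(d+1)\nu_v}{4\deg X}\,Q[\phi].
\]
\end{lemma}

\begin{proof}
All local potentials are continuous, so integration by parts and the Cauchy--Schwarz inequality are justified by the Bedford--Taylor theory \cite{GZ}. Put $I=\int\rd u\wedge\rd^cu\wedge T_\phi$. Since $\Theta^j-\Theta_u^j=-\ddc u\wedge\sum_{i<j}\Theta^i\wedge\Theta_u^{j-1-i}$, we have
\[
\frac1{d+1}\sum_{j=0}^d\int u\,\Theta^j\wedge\Theta_u^{d-j}
=\int u\,\Theta_u^d+\sum_{i=0}^{d-1}\frac{d-i}{d+1}\int\rd u\wedge\rd^cu\wedge\Theta^i\wedge\Theta_u^{d-1-i}
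\ge\int u\,\Theta_u^d+\frac I{d+1}.
\]
By (\textbf{F3}) and the identity $\Theta_u^d-\Theta^d=\ddc u\wedge T_\phi$,
\[
\int u\,\Theta_u^d=\int\phi\,\Theta_u^d=\int\phi\,\Theta^d-\int\rd\phi\wedge\rd^cu\wedge T_\phi\ge\int\phi\,\Theta^d-\sqrt{I\,Q[\phi]}.
\]
Finally, $\frac I{d+1}-\sqrt{IQ[\phi]}\ge-\frac{d+1}4Q[\phi]$, and (\textbf{F2}) gives the result.
\end{proof}

\begin{proposition}\label{prop_var}
Let $v$ be complex and $B>0$. For every $\phi\in C^\infty(X(\C))$ with $\|\phi\|_{C^1}\le B$,
\begin{equation}\label{var}
\int\phi\,\rd(\mu_v-\rho_{F,v})\le C_B\,\cH[F]+C\,Q[\phi].
\end{equation}
\end{proposition}

\begin{proof}
Let $u$ be the envelope of $\phi$. Since $u\le\phi$, we have $\|P\|_{G+\phi,v}\le\|P\|_{G+u,v}$ for every $P$. So (\textbf{F1}) gives
\[
\Lambda_{G+\phi}\ge\Lambda_{G+u}\ge h_{G+u}(X)=:\lambda ,
\]
and $\lambda\le h_G(X)+B$ by (\textbf{F2}). The metrics $G+\phi$ all have one type $(S,A,\alpha)$, depending only on $G$ and $B$, and we may take $A\ge h_G(X)+B$. Proposition \ref{prop_height} and \eqref{twist} yield
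\[
h_G(F)+\nu_v\int\phi\,\rd\rho_{F,v}\ge h_{G+u}(X)-C_B\frac{\log(2+\Omega[F])}{\Omega[F]}.
\]
Now insert Lemma \ref{lem_energy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}\textnormal{(i)} and \textnormal{(ii)}]
Write $\cH=\cH[F]$. Both statements are trivial if $\cH\ge1$, so assume $\cH<1$.

(i) Let $\phi$ be smooth, with $\|\nabla\phi\|_\infty\le1$ and with a zero on $X(\C)$. Then $\|\phi\|_{C^1}\le C$, and $\rd\phi\wedge\rd^c\phi\le C\beta$ for a fixed K\"ahler form $\beta$. For $0<t\le1$,
\[
Q[t\phi]\le Ct^2\int\beta\wedge T_{t\phi}\le Ct^2,
\]
because the last integral depends only on cohomology classes. By \eqref{var},
\[
t\int\phi\,\rd(\mu_v-\rho_{F,v})\le C\cH+Ct^2 .
\]
Take $t=\cH^{1/2}$. Kantorovich duality and smooth approximation of Lipschitz functions give \eqref{main}.

(ii) By the Nullstellensatz, $\max_i|P_i|_v$ and $\max_j|Q_j|_v$ are bounded below on $\{z\in\hX(\C_v):|z|_v=1\}$. Hence $\phi$ is bounded and Lipschitz there, and the metrics $G+t\phi$ with $|t|\le1$ have a common type. Apply Proposition \ref{prop_height} with $\lambda$ equal to the right side of (\textbf{F4}), enlarging $A$ if necessary. With \eqref{twist} this gives
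\[
t\int\phi\,\rd(\mu_v-\rho_{F,v})\le C_\phi(\cH+t^2).
\]
Take rational $t$ of each sign with $\frac12\cH^{1/2}\le|t|\le\cH^{1/2}$.
\end{proof}

\section{Proof of Theorem \ref{thm2}, parts (i) and (ii)}\label{sec_dinfty}
Write $\cH=\cH[F]$ and $r_0=\cH^{1/(n+\tau)}$. In both cases $n=\tau d$ and $h_G(X)=0$. Fix a smooth radial probability density $\psi$ on $\R^n$ supported in $B(0;1/6)$, and put $\psi_r=r^{-n}\psi(\cdot/r)$. Then $\hat\psi\ge1/2$ on the closed unit ball.

We use flat holomorphic coordinates. In case (\textbf{A}) they come from the universal cover $\C^d$. In case (\textbf{T}) they are $y+i\theta$, where $z_j=e^{2\pi(y_j+i\theta_j)}$. Let $\beta$ be the Euclidean K\"ahler form in these coordinates, and fix $r_*>0$ so small that balls of radius $4r_*$ embed in $X(\C)$. If $r_0>r_*$, both statements are trivial. So assume $r_0\le r_*$.

\begin{lemma}\label{lem_L2}
For $r_0\le r\le r_*$ we have $\|\psi_r*\rho_F-1\|_{L^2}^2\le C\cH r^{-\tau}$.
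\end{lemma}

\begin{proof}
Let $\eta\in L^2(\bT^n)$ be real, with $\|\eta\|_{L^2}^2=\cH r^{-\tau}$. This is at most $r^n$ because $r\ge r_0$. By the Cauchy--Schwarz inequality, $b=\psi_r*\eta$ satisfies
\begin{equation}\label{bbound}
|b(\theta)|^2+r^2|\nabla b(\theta)|^2\le Cr^{-n}\int_{B(\theta;r)}\eta^2\le C .
\end{equation}
Fix a smooth $\chi:\R^d\to[0,1]$ that equals $1$ on $B(0;1/2)$ and is supported in $B(0;1)$. Define a smooth function on $X(\C)$ by
\[
\phi=r^2b\quad\text{in case (\textbf{A})},\qquad\phi=r\,b(\theta)\chi(y/r)\quad\text{in case (\textbf{T})}.
\]
By \eqref{bbound}, $\|\phi\|_\infty\le Cr^\tau$ and $\|\phi\|_{C^1}\le C$. We estimate the terms of \eqref{var}.

\textbf{The linear term.} We claim that
\begin{equation}\label{linear}
\int\phi\,\rd(\mu_v-\rho_{F,v})=r^\tau\int_{\bT^n}\eta\,(1-\psi_r*\rho_F)+O(\cH).
\end{equation}
In case (\textbf{A}) there is no error. In case (\textbf{T}) the error is at most
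\[
Cr\,\rho_{F,v}(|y|>r/2)\le C\int|y|\,\rd\rho_{F,v}.
\]
For each coordinate $x_j$ of a point $x\in F$, both $x_j$ and $1/x_j$ have Weil height at most $h_0(x)$. Hence the last integral is at most $Ch_0(F)\le C\cH$.

\textbf{The quadratic term.} Cover the support of $\phi$ by balls $B$ of radius $2r$, centered at the points of a maximal $r$-separated subset of $\operatorname{supp}\mu_v\cong\bT^n$. On the doubled ball $2B$ we can write $\Theta=\ddc U$ with $|U|\le Cr^\tau$. In case (\textbf{T}) take $U=2\pi\max(0,y_1,\dots,y_d)$. In case (\textbf{A}) the form $\Theta$ is translation-invariant, and we take $U$ to be a Hermitian quadratic form centered at the center of $B$.

The envelope $u$ of $\phi$ satisfies $|u|\le\|\phi\|_\infty\le Cr^\tau$. So $U$ and $U+u$ are plurisubharmonic and bounded by $Cr^\tau$ on $2B$. The Chern--Levine--Nirenberg inequality \cite{GZ}, rescaled from the unit ball, gives
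\[
\int_B\beta\wedge T_\phi\le Cr^{2+\tau(d-1)}.
\]
By \eqref{bbound}, we also have
\[
\sup_B|\nabla\phi|^2\le Cr^{2\tau-2-n}\int_{B^*}\eta^2,
\]
where $B^*\subset\bT^n$ is the ball of radius $Cr$ with the same center. The balls $B^*$ have bounded overlap, and $\rd\phi\wedge\rd^c\phi\le C|\nabla\phi|^2\beta$. Summing over $B$ and using $n=\tau d$, we find
\begin{equation}\label{quadratic}
Q[\phi]\le Cr^\tau\|\eta\|_{L^2}^2=C\cH .
\end{equation}

By \eqref{var}, \eqref{linear} and \eqref{quadratic}, we have $r^\tau\int\eta\,(1-\psi_r*\rho_F)\le C\cH$. Taking the supremum over $\eta$ gives
\[
r^\tau(\cH r^{-\tau})^{1/2}\,\|1-\psi_r*\rho_F\|_{L^2}\le C\cH,
\]
which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}\textnormal{(i)} and \textnormal{(ii)}]
For (i), apply Lemma \ref{lem_L2} with $r=\min\{1/R,r_*\}$. Then use Parseval's identity and the bound $\hat\psi(rk)\ge1/2$ for $|k|\le R$.

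For (ii), put $\tilde\rho=\psi_{r_0}*\rho_F$, so that $d_\infty(\rho_F,\tilde\rho)\le r_0$. We estimate $\cE_s[\tilde\rho]$ for $s=n-\frac12$. Use (i) on dyadic shells for $|k|\le1/r_0$, and Lemma \ref{lem_L2} with $r=r_0$ for the remaining frequencies. Since $\tau>1/2$,
\[
\cE_{n-1/2}[\tilde\rho]\lesssim\sum_{1\le2^j\le2/r_0}2^{j(\tau-1/2)}\cH+r_0^{1/2}\,\cH r_0^{-\tau}\lesssim\cH r_0^{1/2-\tau}=r_0^{\,n+1/2}.
\]
As $n\ge2$ and $2n-s=n+\frac12$, inequality \eqref{SW} gives $d_\infty(\tilde\rho,1)\lesssim r_0$. The triangle inequality finishes the proof.
\end{proof}

\section{Optimality of scaling}\label{sec_opt}
Part (iii) of Theorems \ref{thm1} and \ref{thm2} follows from the next result.

\begin{theorem}\label{thm_opt}
\begin{enumerate}
\item[\textnormal{(i)}] In case \textnormal{(\textbf{A})}, for every integer $N\ge1$ there is a Galois orbit $F$ with $\cH[F]\le CN^{-2}$ and $d_1(\rho_{F,v},\mu_v)\ge c/N$.
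\item[\textnormal{(ii)}] In case \textnormal{(\textbf{T})} over $\Q$, for every $0<r<1/8$ there is a Galois orbit $F$ with $\cH[F]\le Cr^{d+1}$ and $d_\infty(\rho_F,1)\ge r$.
\end{enumerate}
\end{theorem}

Both constructions use a tuple $\zeta$ of primitive roots of unity whose orders are distinct primes, all at least $p$. If $p$ is large in terms of $K$, the conjugates of $\zeta$ over $K$ form a product grid with sides of size at least $p-1$. No nonzero polynomial of degree less than $p-1$ vanishes on such a grid.

\begin{proof}[Proof of \textnormal{(i)}]
Fix a finite linear projection $\pi:X\to\bP^d$ defined over $K$. Let $\zeta$ be a $d$-tuple as above. Choose $x\in X(\Kb)$ with $\pi([N]x)=(1:\zeta)$, and let $F$ be its orbit. Since $h_G-h_0\circ\pi$ is bounded,
\[
h_G(x)=N^{-2}h_G([N]x)\le CN^{-2}.
\]
The finite morphism $\pi\circ[N]$ maps a hypersurface section of degree $k$ through $F$ to a hypersurface of degree at most $C_Nk$ through the grid. Hence $\omega[F]\ge(p-1)/C_N$. By Lemma \ref{lem_omega}, $\cH[F]\le CN^{-2}$ once $p$ is large enough.

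Let $Z\subsetneq X(\C)$ be the preimage under $\pi$ of the unit polycircle, a compact set. For a flat metric, the function $N^{-1}\dist([N]\,\cdot\,,Z)$ is $1$-Lipschitz and vanishes on $F$. Since $[N]$ preserves the Haar measure $\mu_v$, its integral against $\mu_v$ is $c/N$, where $c=\int\dist(\cdot,Z)\,\rd\mu_v>0$.
\end{proof}

For (ii) we use the Fekete--Szeg\H{o} theorem over a number field $K'$ \cite{Ca,Ru}. For each embedding $\sigma:K'\to\C$, let $E_\sigma$ be compact and let $U_\sigma\supset E_\sigma$ be open. Suppose that these data are compatible with complex conjugation and that $\prod_\sigma\operatorname{cap}(E_\sigma)>1$. Then there are infinitely many algebraic integers $a$ such that $\tilde\sigma(a)\in U_\sigma$ for every $\sigma$ and every extension $\tilde\sigma$ of $\sigma$ to $K'(a)$.

\begin{proof}[Proof of \textnormal{(ii)}]
Let $\zeta$ be a $(d-1)$-tuple as above, and put $K'=\Q(\zeta)$. Let $\Sigma$ be the set of embeddings $\sigma$ for which all arguments of $\sigma\zeta$ lie in $(-2\pi r,2\pi r)$. It is stable under complex conjugation, and its proportion among all embeddings is at most $(4r)^{d-1}$.

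The arc $\Gamma=\{e^{2\pi i\theta}:2r\le|\theta|\le1/2\}$ has capacity $\cos(2\pi r)$. Put $\varepsilon=r^{d+1}$ and
\[
E_\sigma=\frac{e^\varepsilon}{\cos(2\pi r)}\,\Gamma\quad(\sigma\in\Sigma),\qquad E_\sigma=\{|z|\le e^\varepsilon\}\quad(\sigma\notin\Sigma).
\]
Each of these sets has capacity $e^\varepsilon>1$. Let $U_\sigma$ be the open disc about $0$ of radius $e^\varepsilon\max_{E_\sigma}|z|$, with the closed sector $|\arg z|\le2\pi r$ removed if $\sigma\in\Sigma$.

The algebraic integers $a$ given by the theorem satisfy
\[
h_0(a)\le2\varepsilon+(4r)^{d-1}\log\frac1{\cos(2\pi r)}\le Cr^{d+1}.
\]
By Northcott's theorem we may choose one with $[K'(a):K']\ge p$. Let $F$ be the orbit of $(\zeta,a)$ over $\Q$. Its height is $h_0(a)$.

Suppose that a polynomial over $\Q$ of degree less than $p-1$ vanishes at $(\zeta,a)$. Its coefficients with respect to the last variable vanish at $\zeta$, hence on the grid, so they are zero. Thus $\omega[F]\ge p-1$, and $\cH[F]\le Cr^{d+1}$ for large $p$. By construction $\rho_F$ has no mass in $(-r,r)^d$, and therefore $d_\infty(\rho_F,1)\ge r$.
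\end{proof}

\appendix
\section{Proof of Lemma \ref{lem_disc}}\label{app_disc}
Let $E_1,\dots,E_l$ be forms over $\cO_K$ that generate the ideal of $X$ over $K$, and put $g=M-d$. Since $X$ is smooth, their Jacobian matrix has rank $g$ at every point of $\hX$. If $g=0$, we interpret the empty minor as $1$.

(ii) Given $z$, choose $g$ rows of the Jacobian matrix that are independent at $z$. Their kernel is $T_z\hX$. By Cramer's rule it has a basis whose coordinates are zero or, up to sign, $g\times g$ minors of these rows. These minors are forms of one degree.

(i) Let $v$ be archimedean. The set $\{z\in\hX(\C):|z|_v=1\}$ is compact. Cover it by finitely many relatively compact holomorphic charts of $\hX(\C)$, and take $\gamma$ to be a straight line in one of them. This works for a small enough $\kappa_v$.

Now let $v$ be finite. The $g\times g$ minors of the Jacobian matrix have no common zero on $X$. By the Nullstellensatz there are $0\ne a\in\cO_K$ and $N\ge1$ such that each $az_i^N$ lies in the ideal of $\cO_K[z]$ generated by these minors and the $E_j$. Put $\kappa_v=|a|_v$. If $z\in\hX(\C_v)$ and $|z|_v=1$, then some $g\times g$ submatrix $J$ at $z$ has $|\det J|_v\ge\kappa_v$. The entries of $J^{-1}$ are then bounded by $1/\kappa_v$.

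Let $E$ be the vector of the $g$ equations that correspond to the rows of $J$. Write
\[
E(z+\xi)=DE(z)\xi+R(\xi),
\]
where $R$ has $v$-integral coefficients and only terms of degree at least two. We look for $\gamma(t)=z+tw+Y(t)$, where $Y(t)=\sum_{j\ge2}Y_jt^j$ lies in the span of the $g$ coordinate directions that correspond to the columns of $J$. Since $DE(z)w=0$, the equation $E(\gamma(t))=0$ becomes
\[
Y(t)=-J^{-1}R\big(tw+Y(t)\big).
\]
This determines $Y_j$ from $w,Y_2,\dots,Y_{j-1}$. If these have norm at most $\kappa_v$, the ultrametric inequality gives $|Y_j|_v\le\kappa_v^{-1}\kappa_v^2=\kappa_v$. Thus $\gamma$ converges for $|t|_v<1$, and $|\gamma(t)-z|_v\le|t|_v$.

Finally, $\{E=0\}$ contains $\hX$, and both are smooth of dimension $d+1$ at $z$. So they have the same formal neighborhood at $z$. Hence every $E_j\circ\gamma$ is the zero power series, and $\gamma$ takes values in $\hX$. \qed

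\section{The degree $\Omega$ and canonical metrics}\label{app_omega}

\begin{lemma}\label{lem_omega}
We always have $\Omega[F]\ge1/\deg X$. If $F$ is a single Galois orbit, then $\Omega[F]\le\omega[F]\le C\,\Omega[F]$, with $C$ depending only on $X$.
\end{lemma}

\begin{proof}
The multiplicity of a divisor at a point is at most its degree. So $\ord_xP\le\deg P\cdot\deg X$, which gives the first claim. The inequality $\Omega[F]\le\omega[F]$ is immediate from the definitions.

For the converse, let $P$ be a form as in \eqref{Hdef} that vanishes at some point of $F$. Replacing $P$ by the product of its conjugates does not change the ratio in \eqref{Hdef}. So we may assume that $P$ is defined over $K$. It then has the same order $m\ge1$ at all points of $F$, and the ratio is $k/m$, where $k=\deg P$.

The $\Q$-divisor $D=\frac dm\operatorname{div}(P|_X)$ has multiplicity $d$ at each point of $F$. Hence its multiplier ideal $\mathcal J(D)$ vanishes on $F$ \cite[Proposition 9.3.2]{La}. By Nadel vanishing and Castelnuovo--Mumford regularity \cite[Proposition 9.4.26]{La}, the sheaf $L^j\otimes\mathcal J(D)$ is globally generated as soon as $(j-d)L-K_X-D$ is ample. This holds for $j\ge dk/m+C$. After increasing $C$, every section of $L^j$ is the restriction of a form. Therefore $\omega[F]\le dk/m+C+1\le C'k/m$, where we used $k/m\ge1/\deg X$.
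\end{proof}

\begin{lemma}\label{lem_dyn}
Let $f:X\to X$ be defined over $K$, with $f^*L\cong L^q$ and $q\ge2$. Then its canonical metric satisfies \textnormal{(\textbf{H1})} and \textnormal{(\textbf{H2})}, and $h_G(X)=0$.
\end{lemma}

\begin{proof}
Semipositivity and $h_G(X)=0$ are proved in \cite[\S2]{Zh}. H\"older continuity is also known (see \cite{KS} for finite places), and we recall the argument. It is unaffected by replacing $L$ with a power. So we may assume that $f$ lifts to a map $\tilde f:\hX\to\hX$ given by forms of degree $q$.

The function $\gamma_v=\log|\tilde f|_v-q\log|\cdot|_v$ descends to $X(\C_v)$. By the Nullstellensatz it is bounded, and it is zero for all but finitely many $v$. It follows that $f$ and $\gamma_v$ are Lipschitz for the projective distance $\delta_v(x,x')=|z\wedge z'|_v/(|z|_v|z'|_v)$. The canonical metric is
\[
G_v=\log|\cdot|_v+\sum_{j\ge0}q^{-j-1}\gamma_v\circ f^j .
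\]
Let $\Lambda>q$ be a Lipschitz constant for $f$. The values of the sum at $x$ and $x'$ differ by at most
\[
C\sum_{j\ge0}q^{-j}\min\{1,\Lambda^j\delta_v(x,x')\}\le C\,\delta_v(x,x')^{\log q/\log\Lambda}.
\]
Only finitely many places contribute, so (\textbf{H2}) follows.
\end{proof}

\begin{thebibliography}{BBGZ}
\bibitem[BP]{BP} M. Baker and C. Petsche, Global discrepancy and small points on elliptic curves, \emph{Int. Math. Res. Not.} (2005).
\bibitem[BM]{BM} R. Baker and D. Masser, Galois distribution on tori: a refinement, examples, and applications, \emph{Int. Math. Res. Not.} (2023).
\bibitem[BB]{BB} R. Berman and S. Boucksom, Growth of balls of holomorphic sections and energy at equilibrium, \emph{Invent. Math.} 181 (2010).
\bibitem[BBGZ]{BBGZ} R. Berman, S. Boucksom, V. Guedj and A. Zeriahi, A variational approach to complex Monge--Amp\`ere equations, \emph{Publ. Math. IH\'ES} 117 (2013).
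\bibitem[BeDu]{BeDu} F. Berteloot and C. Dupont, Une caract\'erisation des endomorphismes de Latt\`es par leur mesure de Green, \emph{Comment. Math. Helv.} 80 (2005).
\bibitem[Bi]{Bi} Yu. Bilu, Limit distribution of small points on algebraic tori, \emph{Duke Math. J.} 89 (1997).
\bibitem[Bo]{Bo} J.-B. Bost, Algebraic leaves of algebraic foliations over number fields, \emph{Publ. Math. IH\'ES} 93 (2001).
\bibitem[BD]{BD} J.-Y. Briend and J. Duval, Exposants de Liapounoff et distribution des points p\'eriodiques d'un endomorphisme de $\mathbf{CP}^k$, \emph{Acta Math.} 182 (1999).
\bibitem[Ca]{Ca} D. Cantor, On an extension of the definition of transfinite diameter and some applications, \emph{J. Reine Angew. Math.} 316 (1980).
\bibitem[CD]{CD} E. Carneiro and M. K. Das, Effective equidistribution of Galois orbits for mildly regular test functions, preprint (2024).
\bibitem[CHM]{CHM} D. Chafa\"{\i}, A. Hardy and M. Ma\"{\i}da, Concentration for Coulomb gases and Coulomb transport inequalities, \emph{J. Funct. Anal.} 275 (2018).
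\bibitem[CL]{CL} A. Chambert-Loir, Mesures et \'equidistribution sur les espaces de Berkovich, \emph{J. Reine Angew. Math.} 595 (2006).
\bibitem[DNS]{DNS} C. D'Andrea, M. Narv\'aez-Clauss and M. Sombra, Quantitative equidistribution of Galois orbits of small points in the $N$-dimensional torus, \emph{Algebra Number Theory} 11 (2017).
\bibitem[DDK]{DDK} H. De Th\'elin, T.-C. Dinh and L. Kaufmann, Exponential equidistribution of periodic points for endomorphisms of $\bP^k$, preprint (2025).
\bibitem[ET]{ET} P. Erd\H{o}s and P. Tur\'an, On the distribution of roots of polynomials, \emph{Ann. of Math.} 51 (1950).
\bibitem[EV]{EV} H. Esnault and E. Viehweg, Sur une minoration du degr\'e d'hypersurfaces s'annulant en certains points, \emph{Math. Ann.} 263 (1983).
\bibitem[FRL]{FRL} C. Favre and J. Rivera-Letelier, \'Equidistribution quantitative des points de petite hauteur sur la droite projective, \emph{Math. Ann.} 335 (2006).
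\bibitem[GZ]{GZ} V. Guedj and A. Zeriahi, \emph{Degenerate Complex Monge--Amp\`ere Equations}, EMS Tracts in Mathematics 26, 2017.
\bibitem[KS]{KS} S. Kawaguchi and J. H. Silverman, Nonarchimedean Green functions and dynamics on projective space, \emph{Math. Z.} 262 (2009).
\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry II}, Springer, 2004.
\bibitem[Mi]{Mi} M. Mignotte, Sur un th\'eor\`eme de M. Langevin, \emph{Acta Arith.} 54 (1989).
\bibitem[Pe]{Pe} C. Petsche, A quantitative version of Bilu's equidistribution theorem, \emph{Int. J. Number Theory} 1 (2005).
\bibitem[Ru]{Ru} R. Rumely, \emph{Capacity Theory on Algebraic Curves}, Lecture Notes in Math. 1378, Springer, 1989.
\bibitem[SW1]{SW1} R. Shu and J. Wang, The sharp Erd\H{o}s--Tur\'an inequality, arXiv:2109.11006.
\bibitem[SW2]{SW2} R. Shu and J. Wang, Generalized Erd\H{o}s--Tur\'an inequalities and stability of energy minimizers, arXiv:2110.03019.
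\bibitem[SUZ]{SUZ} L. Szpiro, E. Ullmo and S. Zhang, \'Equir\'epartition des petits points, \emph{Invent. Math.} 127 (1997).
\bibitem[Wa]{Wa} M. Waldschmidt, Propri\'et\'es arithm\'etiques de fonctions de plusieurs variables (II), in \emph{S\'eminaire Pierre Lelong 1975/76}, Lecture Notes in Math. 578, Springer, 1977.
\bibitem[Ya]{Ya} J. W. Yap, Quantitative equidistribution of small points for canonical heights, preprint (2024).
\bibitem[Yu]{Yu} X. Yuan, Big line bundles over arithmetic varieties, \emph{Invent. Math.} 173 (2008).
\bibitem[Zh]{Zh} S. Zhang, Small points and adelic metrics, \emph{J. Algebraic Geom.} 4 (1995).
\end{thebibliography}
\end{document}
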